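\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,microtype,amssymb,mathtools,amsthm,enumitem,hyperref}
\hypersetup{hidelinks}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Aff}{\mathrm{Sm}^{\mathrm{aff}}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spe}{\operatorname{sp}}
\title[Integral base change]{Integral base change for motivic cohomology and imperfect residue fields}
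\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study Voevodsky's conjecture that the motivic cohomology spectrum built from finite correspondences commutes with base change. We prove it with integral coefficients for schemes of dimension at most three of finite type over a perfect field, for schemes of dimension at most two of finite type over $\Z$, and for finite-dimensional noetherian schemes whose residue fields of characteristic $p>0$ satisfy $[k:k^p]\leq p$. Over these bases the spectrum agrees with Spitzweck's. No prime is inverted, and the singularities and the ramification are arbitrary. The proof isolates the role of imperfection. At a point with $[k:k^p]=p^\delta$, translation of supports shows that the defect of base change is $(-\delta)$-effective. A cancellation theorem for cycles on henselizations computes the defect in each weight. Base change at the point thus reduces to an explicit statement in the single weight $\delta$, which we prove for $\delta\leq1$.
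\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}
Voevodsky's motivic cohomology spectrum is assembled from groups of finite relative cycles. These groups make sense over every noetherian base, but nothing in their definition forces the spectra over different bases to be pullbacks of one another. Voevodsky conjectured that they are \cite[Conjecture~17]{VoevOpen}; see also \cite[Conjecture~11.2.22]{CD}. The conjecture is known once the residue characteristics are inverted. This paper concerns the remaining torsion, and shows that it is governed by the imperfection of the residue fields.

Let $S$ be a noetherian scheme of finite Krull dimension, and let $\DM(S,\Z)$ be the stable category of Nisnevich motives with finite transfers. Forgetting the transfers on its unit gives a commutative ring spectrum $H\Z_S\in\SH(S)$. Write $M\Z_S$ for Spitzweck's spectrum \cite{Spitzweck}, which is by definition pulled back from $\Spec\Z$. For $f:T\to S$ there are canonical maps
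\[
 \tau_f:f^*H\Z_S\longrightarrow H\Z_T,
 \qquad
 \mu_S:M\Z_S\longrightarrow H\Z_S.
\]
For a field $k$ of characteristic $p>0$, the \emph{degree of imperfection} $\delta(k)$ is defined by $[k:k^p]=p^{\delta(k)}$. In characteristic zero we put $\delta(k)=0$.

\begin{theorem}[Integral base change]\label{thm:main}
Consider the class of schemes that are smooth over a scheme of one of the following kinds:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item a scheme of finite type over a perfect field, of dimension at most three;
\item a scheme of finite type over $\Z$, of dimension at most two;
\item a noetherian scheme of finite dimension all of whose residue fields have $\delta\leq1$.
\end{enumerate}
For every $S$ in this class, $\mu_S$ is an equivalence of commutative ring spectra. For every morphism $f:T\to S$ between members of the class, $\tau_f$ is an equivalence.
\end{theorem}

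The schemes in (a)--(c) may be non-normal or non-reduced. Case (b) includes wildly ramified surfaces such as $\Spec\Z[u^{\pm1},x]/(p-ux^p)$, where the generic point of the fibre at $p$ has multiplicity $p$ and an imperfect residue field.

\begin{corollary}\label{cor:cohomology}
For $X$ in the class of Theorem~\ref{thm:main}, the groups
$\operatorname{Hom}_{\DM(X,\Z)}(\Z,\Z(n)[m])$
are the $\A^1$-invariant motivic cohomology groups of \cite{BEM}. They have long exact sequences for abstract blow-up squares within this class. If $X$ is smooth over a Dedekind domain of mixed characteristic whose residue fields have $\delta\leq1$, they are computed by the Zariski hypercohomology of Bloch's cycle complexes.
\end{corollary}

\subsection*{Earlier base change theorems}
Cisinski and D\'eglise treated rational coefficients over excellent geometrically unibranch bases \cite[Theorem~16.1.4]{CD}, and regular schemes over a field \cite{CDIntegral}. Zhang proved the rational conjecture for all finite-dimensional noetherian bases \cite{ZhangEtale}, and then the conjecture for coefficients in which the residue characteristics are invertible \cite[Theorem~1.3]{ZhangSlice}. His method kills the defect in a telescope of coordinate $p$th power maps. These maps act by $p^n$ in weight $n$, so the telescope does not see $p$-torsion.

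Bachmann, Elmanto and Morrow proved that the zeroth slice of the sphere commutes with every base change \cite[Corollary~9.7]{BEM}; it agrees with $M\Z$ by \cite[Theorem~B.4]{BH}. Hoyois described $M\Z$ by framed correspondences \cite[Theorem~21]{Hoyois}. These are integral theorems, but they do not identify $M\Z_S$ with the spectrum defined by finite correspondences.

\subsection*{The comparison at a point}
For a point $s$ of any base $S$, with inclusion $i_s:\Spec k(s)\to S$, put
\[
 N_s=\operatorname{fib}\bigl(\tau_{i_s}:i_s^*H\Z_S\longrightarrow H\Z_{k(s)}\bigr).
\]
In Section~\ref{sec:henselian} we define specialization maps $\spe_n$. The source of $\spe_n$ is the Suslin complex of weight $n$ formed with simplices henselized along the fibre over $s$. Its target is the ordinary Suslin complex over $k(s)$.

\begin{theorem}[Pointwise comparison]\label{thm:point}
Let $S$ be noetherian of finite dimension, let $s\in S$, and suppose that $\delta=\delta(k(s))$ is finite.
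\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item The spectrum $N_s$ is $(-\delta)$-effective.
\item It vanishes if and only if $\spe_\delta$ is a Nisnevich-local quasi-isomorphism.
\item It vanishes if $\delta\leq1$.
\end{enumerate}
\end{theorem}

This falls short of deciding the whole conjecture. For $\delta\geq2$ we verify the criterion only at special points, and we do not settle it even for all ramified discrete valuation rings; see Remark~\ref{rem:scope}.

\subsection*{The geometric argument}
A finite cycle in $\A^n_U$ can be translated by a vector $v\in\A^n_U$. The translate avoids the origin unless $v$ lies in the support, which has codimension at least $n$ in every fibre. We use this to build the $n$th level of $H\Z_S$ from quotients $X/(X\setminus Z)$ with $Z$ of fibrewise codimension at least $n$. The argument is in the spirit of the coniveau methods of \cite{FS,Levine} and of the birational arguments of \cite{VoevSlice,BE}. Over a perfect field such a quotient is $n$-effective. Over an imperfect field $Z$ may be nowhere smooth, and we show that at most $\delta$ Tate twists are lost.

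A $(-\delta)$-effective spectrum is detected by its cohomology in weight $\delta$. To compute this for $i_s^*H\Z_S$, we adapt Voevodsky's proof of cancellation \cite{VoevCancel} to cycles defined only near the closed fibre. Framed correspondences over the residue field lift to such neighbourhoods uniquely up to homotopy, an idea taken from \cite{Hoyois,DKO}. This lets us apply Druzhinin's strict homotopy invariance theorem \cite{Druzhinin}, which holds over imperfect fields and is an essential input. In weight one, cycles are divisors of polynomials, and the kernel of specialization is contracted linearly.

On a threefold over a perfect field, the points with $\delta\geq2$ have local rings of dimension at most one. Up to a subintegral modification their henselizations are those of cones, and scaling gives the comparison there.

\subsection*{Organization and conventions}
Section~\ref{sec:formal} recalls the cycle spectrum and reduces to points. Section~\ref{sec:supports} proves the effectivity bound. Section~\ref{sec:henselian} computes the levels of $i_s^*H\Z_S$. Section~\ref{sec:contractions} treats weight one and conical points. Section~\ref{sec:conclusion} deduces the theorems.

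Schemes are noetherian of finite Krull dimension, and $\Sm_S$ consists of separated smooth $S$-schemes of finite type. We write $\SH^{S^1}(S)$ for the $\infty$-category of $\A^1$-invariant Nisnevich sheaves of spectra on $\Sm_S$, and $L_{\Nis}$, $L_{\mathrm{mot}}$ for Nisnevich and motivic localization. Complexes of presheaves are regarded as presheaves of spectra, and $C_*F=F(-\times\Delta^\bullet)$. Inverting $\G=(\G_m,1)$ gives $\SH(S)$, with the adjunction $\Sigma^\infty_\G\dashv\Omega^\infty_\G$. An object of $\SH(k)$ is \emph{$n$-effective} if it lies in the localizing subcategory generated by the objects $\G^{\wedge n}\wedge\Sigma^\infty X_+$, $X\in\Sm_k$.

\section{The cycle spectrum and reduction to points}\label{sec:formal}
\subsection{Relative cycles}
For $X\to V$ separated of finite type, let $c(X/V)$ be the group of finite relative cycles with integral specializations \cite[\S3]{SV}, \cite[\S\S8--9]{CD}. An element $W$ is a cycle whose components are finite over $V$ and dominate components of $V$, subject to the following condition. For each $v\in V$ there is an integral zero-cycle $W_v$ on $X_v$ with this property: whenever $R$ is a discrete valuation ring and $\Spec R\to V$ sends the generic point to a generic point of $V$ and the closed point to $v$, the flat extension of the generic cycle over $R$ specializes to the base change of $W_v$. We call such a map a \emph{trait} through $v$.

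Relative cycles pull back along every morphism $V'\to V$. Pullback is computed on the fibres $W_v$, and the support of the pullback lies in the inverse image of the support $|W|$. They push forward along $V$-morphisms, and a finite flat $V$-scheme mapping to $X$ defines one. We use three further properties.
\begin{enumerate}[label=\textup{(Z\arabic*)},leftmargin=3em]
\item Relative cycles commute with cofiltered limits of bases along affine transition maps that send generic points to generic points \cite[\S9.3]{CD}.
\item If $V'\to V$ is finite and \emph{subintegral}, that is, bijective with trivial residue field extensions, then $c(X/V)=c(X_{V'}/V')$. Indeed, points and residue fields correspond, and traits lift uniquely by the valuative criterion.
\item If a Cartier divisor meets an equidimensional relative cycle properly in every fibre, the intersection is a relative cycle, and its formation commutes with base change \cite[\S3]{VoevCancel}.
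\end{enumerate}

For a smooth $\Z$-scheme $Y$, put $L(Y)(V)=c(Y\times V/V)$. This is a presheaf on all our schemes. In the idempotent completion of the category of finite correspondences, $\G$ denotes the summand of $\G_m$ complementary to the point $1$. Put $L_n=L(\G^{\otimes n})$. Tensoring a correspondence with the identity of $\G$ gives maps
\[
 \sigma:L_n\longrightarrow\Omega L_{n+1},
 \qquad \Omega F=F(-\otimes\G).
\]
The spectrum $H\Z_S$ is represented by the prespectrum $(L_n|_{\Sm_S},\sigma)$, so that
\begin{equation}\label{eq:presentation}
 H\Z_S\simeq\operatorname*{colim}_n\ \G^{\wedge-n}\wedge\Sigma^\infty_\G L_n,
\end{equation}
and $\tau_f$ is induced by pullback of cycles. See \cite[Proposition~6.3.9 and Definition~11.2.17]{CD} and \cite[Proposition~2.2]{ZhangSlice}.

\subsection{Formal cases of base change}
\begin{lemma}\label{lem:formal}
The map $\tau_f$ is an equivalence if $f$ is smooth, if $f$ is the henselization of $S$ at a point, or if $f$ is an extension of fields.
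\end{lemma}
\begin{proof}
Pullback of presheaves along a smooth morphism is restriction, which gives the first case. Along a limit of smooth morphisms as in (Z1), it is a filtered colimit of restrictions, so (Z1) identifies $f^*L_n$ with $L_n$. This covers henselizations. It also covers any field over its prime field, since the prime field is perfect. Two-out-of-three gives all field extensions.
\end{proof}

The ring map $\mu_S$ comes from \cite[Theorem~21]{Hoyois}; it satisfies $\mu_T\simeq\tau_f\circ f^*\mu_S$ \cite[Proposition~2.4]{ZhangSlice}. Over a prime field, its source and target are both identified by their units with the zeroth slice of the sphere \cite{Spitzweck}, \cite[Theorem~10.5.1]{Levine}. Thus $\mu$ is an equivalence over prime fields, and over all fields by Lemma~\ref{lem:formal}.

\begin{proposition}\label{prop:points}
If $N_s=0$ for every $s\in S$, then $\mu_S$ is an equivalence. If $T\to S$ is smooth at a point $t$ with image $s$, and $N_s=0$, then $N_t=0$.
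\end{proposition}
\begin{proof}
If $N_s=0$, the identity $\mu_{k(s)}\simeq\tau_{i_s}\circ i_s^*\mu_S$ shows that $i_s^*\mu_S$ is an equivalence. The functors $i_s^*$ are jointly conservative \cite[Proposition~4.3.17]{CD}. For the second assertion, apply Lemma~\ref{lem:formal} to $T\to S$ near $t$ and to $k(t)/k(s)$. It identifies $N_t$ with the pullback of $N_s$.
\end{proof}

\section{Supports and effectivity}\label{sec:supports}
\subsection{Translation of supports}
Let $\mathcal C_n(S)\subset\SH^{S^1}(S)$ be the localizing subcategory generated by the quotients
\[
 \A^n_U/(\A^n_U\setminus Z),\qquad U\in\Sm_S,\quad Z\subset\A^n_U\text{ closed and finite over }U.
\]

\begin{proposition}\label{prop:supports}
For every $S$ and every $n\geq1$, the object $L_{\mathrm{mot}}L_n$ belongs to $\mathcal C_n(S)$.
\end{proposition}
\begin{proof}
For $I\subseteq\{1,\ldots,n\}$, let $A_I\subset\A^n$ be the open where $x_i\neq0$ for all $i\in I$. The projections $A_I\to\G_m^I$ induce $\A^1$-homotopy equivalences on $L(-)$. Hence the total cofibre of the cube $I\mapsto L(A_I)$ is motivically equivalent to $L_n[n]$.

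The Eilenberg--MacLane spectrum of an abelian group $A$ is the colimit of the spectra $\Sigma^{-m}\Sigma^\infty B^mA$, and $B^mA$ is the realization of a multisimplicial set with terms $A^q$. Both descriptions are natural in $A$. Base points contribute a constant cube, whose total cofibre is zero. It therefore suffices to fix $q$, regard
\[
 F_I=L(A_I)^q
\]
as a presheaf of \emph{sets}, and show that the total cofibre of $I\mapsto\Sigma^\infty_+F_I$ lies in $\mathcal C_n(S)$.

For $U\in\Sm_S$, consider pairs $(W,Z)$, where $W\in F_\varnothing(U)$ and $Z=(Z_1,\ldots,Z_n)$ is a tuple of closed subsets of $\A^1_U$, finite over $U$, such that $Z_i$ contains the $i$th projection of the support of every entry of $W$. Order the pairs with the same $W$ by inclusion. They form a presheaf of posets. Let $\widetilde F_I(U)$ be the nerve of the subposet where $Z_i$ misses the zero section for $i\in I$. The map $\widetilde F_I\to F_I$ is an objectwise equivalence, because each fibre has a least element.

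Let $X_I(U)$ be the nerve of the poset of triples $(W,Z,v)$, where $v\in\A^n(U)$ and the section $v_i$ misses $Z_i$ for $i\in I$. The order again only enlarges $Z$. Setting $v=0$, and translating $W$ by $-v$, define maps of cubes
\[
 \widetilde F_I\longrightarrow X_I\longrightarrow F_I.
\]
Their composite is the equivalence above. Thus the cube $F$ is a retract of the cube $X$.

We examine $X$ in one simplicial degree $m$. An $m$-simplex $\xi$ of $\widetilde F_\varnothing(U)$ consists of $W$ and a chain $Z^0\leq\cdots\leq Z^m$. The pullback along $\xi$ of the projection $(X_I)_m\to(\widetilde F_\varnothing)_m$ is represented by the open subscheme
\[
 U_I(\xi)=\{v\in\A^n_U: v_i\notin Z^m_i\text{ for }i\in I\}.
\]
Every presheaf is the homotopy colimit of the representables mapping to it, and colimits of presheaves are universal. So the cube $I\mapsto(X_I)_m$ is a homotopy colimit of the cubes $I\mapsto U_I(\xi)$. By Zariski descent, the total cofibre of the latter is $\A^n_U/(\A^n_U\setminus Z')$, where $Z'=Z^m_1\times_U\cdots\times_UZ^m_n$ is finite over $U$. Taking the colimits over $\xi$ and $m$ and passing to the retract proves the proposition.
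\end{proof}

\subsection{The loss due to imperfection}
\begin{lemma}\label{lem:imperfection}
Let $k$ be a field with $\delta=\delta(k)$ finite, let $X\in\Sm_k$, and let $Z\subset X$ be closed of codimension at least $n$. Then $\Sigma^\infty X/(X\setminus Z)$ is $(n-\delta)$-effective.
\end{lemma}
\begin{proof}
We may assume $n>\delta$. Let $x$ be a generic point of $Z$, with maximal ideal $\mathfrak m\subset\cO_{X,x}$. We claim that the kernel of
\[
 d:\mathfrak m/\mathfrak m^2\longrightarrow\Omega^1_{X/k}\otimes k(x)
\]
has dimension at most $\delta$. In characteristic zero the map is injective. In characteristic $p$, the corresponding map to $\Omega^1_{X/\mathbb F_p}\otimes k(x)$ is injective, since $k(x)$ is separable over $\mathbb F_p$. The kernel of $\Omega^1_{X/\mathbb F_p}\otimes k(x)\to\Omega^1_{X/k}\otimes k(x)$ is a quotient of $\Omega^1_{k/\mathbb F_p}\otimes_kk(x)$, which has dimension $\delta$. This proves the claim.

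As $\dim\mathfrak m/\mathfrak m^2\geq n$, there are $f_1,\ldots,f_{n-\delta}\in\mathfrak m$ with independent differentials over $k$. On a small open $V\ni x$ they cut out a \emph{smooth} $k$-subscheme $Y\supset Z\cap V$ with trivial normal bundle. Apply homotopy purity \cite{MV} to $Y\subset V$ and to $Y\setminus Z\subset V\setminus Z$, and take the cofibre. This gives
\[
 V/(V\setminus Z)\simeq(S^1\wedge\G)^{\wedge(n-\delta)}\wedge Y/(Y\setminus Z).
\]
Put $Z'=Z\setminus V$. Zariski excision gives a cofibre sequence
\[
 V/(V\setminus Z)\longrightarrow X/(X\setminus Z)\longrightarrow X/(X\setminus Z'),
\]
and noetherian induction on $Z$ finishes the proof.
\end{proof}

\begin{corollary}\label{cor:effective}
If $\delta=\delta(k(s))$ is finite, then $N_s$ is $(-\delta)$-effective.
\end{corollary}
\begin{proof}
The functor $i_s^*$ takes a generator of $\mathcal C_n(S)$ to $\A^n_{U_s}/(\A^n_{U_s}\setminus Z_s)$, and $Z_s$ has codimension at least $n$. Proposition~\ref{prop:supports} and Lemma~\ref{lem:imperfection} show that $i_s^*\Sigma^\infty_\G L_n$ is $(n-\delta)$-effective for $n\geq1$. By \eqref{eq:presentation}, $i_s^*H\Z_S$ is $(-\delta)$-effective. The same argument over $\Spec k(s)$ applies to $H\Z_{k(s)}$.
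\end{proof}

\section{Henselian cycles and cancellation}\label{sec:henselian}
By Lemma~\ref{lem:formal}, $N_s$ does not change when $S$ is henselized at $s$. In this section $S$ is henselian local, with maximal ideal $\mathfrak m$, closed point $i:\Spec k\to S$, and open complement $j$. The field $k$ is arbitrary. We work on the category $\Aff_S$ of affine smooth $S$-schemes, which has the same Nisnevich sheaves as $\Sm_S$.

\subsection{Neighbourhoods of the closed fibre}
A \emph{neighbourhood} of $U\in\Aff_S$ is an affine \'etale map $U'\to U$ that is an isomorphism on closed fibres. Their limit is the henselization $U^h$ along $U_s$. For a presheaf $F$, put
\[
 F^h(U)=\operatorname*{colim}_{U'}F(U').
\]
Restriction of cycles to the closed fibre defines the maps of the introduction:
\begin{equation}\label{eq:sp}
 \spe_n:C_*L_n^h(U)\longrightarrow C_*L_n(U_s).
\end{equation}
In degree $m$, the source is $L_n((U\times\Delta^m)^h)$, by (Z1).

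We use Elkik's lifting theorems \cite{Elkik}. Every affine smooth $k$-scheme lifts to $\Aff_S$. If $(A,I)$ is a henselian pair over $S$ and $X\in\Aff_S$, then $X(A)\to X(A/I)$ is surjective. In particular, two lifts of the same $k$-scheme have a common neighbourhood.

\begin{lemma}\label{lem:finite-part}
Let $Z\to U$ be separated and quasi-finite, with $Z_s$ finite over $U_s$. After replacing $U$ by a neighbourhood, $Z=Z^f\sqcup Z'$, where $Z^f$ is finite over $U$ and $Z'_s$ is empty.
\end{lemma}
\begin{proof}
Work over $U^h$. Zariski's main theorem embeds $Z$ as an open in a finite scheme $\overline Z$. The subset $Z_s$ is open and closed in $\overline Z_s$, and so lifts to an open and closed $Z^f\subset\overline Z$. The closed set $Z^f\setminus Z$ is finite over $U^h$ with empty closed fibre, hence empty. The decomposition descends to a neighbourhood.
\end{proof}

If $F$ is a presheaf with transfers, then so is $F^h$. Indeed, let $\alpha$ be a finite correspondence from $V$ to $U$, and let $U'$ be a neighbourhood of $U$. The scheme $|\alpha|\times_VV^h$ is henselian along its closed fibre, so its map to $U$ lifts uniquely to $U'$. This lifts $\alpha$ to a correspondence from a neighbourhood of $V$ to $U'$. Uniqueness gives compatibility with composition.

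\subsection{Strict homotopy invariance}
Recall that a framed correspondence of level $m$ from $V$ to $U$ consists of a closed subset $Z\subset\A^m_V$, finite over $V$, and a morphism $(\varphi,g)$ from the henselization of $\A^m_V$ along $Z$ to $\A^m\times U$, with $\varphi^{-1}(0)=Z$ as sets. The scheme $\varphi^{-1}(0)$ is finite flat over $V$. Taking its cycle defines a functor to finite correspondences \cite[\S5.3]{EHKSY}. This functor is additive for disjoint unions of supports and sends the suspension correspondence to the identity. A framed presheaf of abelian groups is \emph{linear} if it is additive in this sense, and \emph{quasi-stable} if suspension acts invertibly.

\begin{theorem}[Druzhinin \cite{Druzhinin}]\label{thm:druzhinin}
Let $k$ be any field, and let $h_0$ be an $\A^1$-invariant quasi-stable linear framed presheaf on $\Sm_k$. Then $H^q_{\Nis}(-,a_{\Nis}h_0)$ is $\A^1$-invariant for every $q\geq0$.
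\end{theorem}

This extends the theorem of Garkusha and Panin \cite{GP} for perfect fields.

\begin{lemma}\label{lem:descent}
Let $h$ be an $\A^1$-invariant presheaf with transfers on $\Aff_S$ that inverts all neighbourhood maps $U'\to U$. Then $h(U)\simeq h_0(U_s)$, naturally in $U$, for a presheaf $h_0$ as in Theorem~\ref{thm:druzhinin}. Consequently $H^q_{\Nis}(-,a_{\Nis}h)$ is $\A^1$-invariant for every $q$.
\end{lemma}
\begin{proof}
Consider the category with objects $\Aff_S$ whose morphisms from $V$ to $U$ are framed correspondences from a neighbourhood of $V$ to $U$, up to shrinking the neighbourhood. It acts on $h$ through finite correspondences. Reduction to the closed fibre is a functor to framed correspondences between affine smooth $k$-schemes, and it is essentially surjective. To descend $h$, it suffices to show that this functor is full and that morphisms with the same reduction are $\A^1$-homotopic.

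Let $(Z,\varphi,g)$ be a framed correspondence from $V_s$ to $U_s$, and let $\mathcal N$ be the henselization of $\A^m_V$ along $Z$. The morphism $(\varphi,g)$ is defined on $\mathcal N_s$. The pair $(\mathcal N,\mathcal N_s)$ is henselian, so it lifts to
\[
 (\widetilde\varphi,\widetilde g):\mathcal N\longrightarrow\A^m\times U.
\]
Spread this out to an \'etale neighbourhood of $Z$ on which $\widetilde\varphi^{-1}(0)$ is quasi-finite over $V$ and has closed fibre $Z$. Apply Lemma~\ref{lem:finite-part} and discard the part with empty closed fibre. After shrinking $V$ once more, the finite part embeds in $\A^m_V$ by Nakayama's lemma. We obtain a lift of the framed correspondence. Every lift arises in this way, from the restriction of its defining morphism to $\mathcal N$.

Given two lifts, let $\mathcal N'$ be the henselization of $\A^m_{V\times\A^1}$ along $Z\times\A^1$, and let $\lambda$ be the coordinate on $\A^1$. The ideal $\lambda(\lambda-1)\mathfrak m$ cuts out the scheme-theoretic union of $\mathcal N'_s$ and two copies of $\mathcal N$. The two lifts and their common reduction glue to a morphism from this union to $\A^m\times U$. It lifts to $\mathcal N'$, and the preceding construction turns it into the required homotopy.

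We have defined $h_0$ on affine schemes. It is $\A^1$-invariant, linear and quasi-stable. Its additive right Kan extension to all smooth $k$-schemes, along linear framed correspondences, keeps these properties and the same values on affines. Finally, $a_{\Nis}h=i_*a_{\Nis}h_0$, as one checks on stalks, and $i_*$ is exact for the Nisnevich topology. Theorem~\ref{thm:druzhinin} gives the last assertion.
\end{proof}

\begin{proposition}\label{prop:model}
Let $F$ be a presheaf with transfers on $\Sm_S$, and put $K=C_*F^h$. Then
\[
 L_{\Nis}K\simeq i_*i^*L_{\mathrm{mot}}F,
 \qquad
 L_{\Nis}\Omega K\xrightarrow{\ \simeq\ }\Omega L_{\Nis}K.
\]
\end{proposition}
\begin{proof}
The map $F\to F^h$ is an isomorphism on Nisnevich stalks at points of the closed fibre, and the other stalks of $F^h$ vanish. Its fibre is therefore Nisnevich-locally $j_\sharp j^*F$. The localization theorem \cite{MV}, \cite[Corollary~5]{Hoyois} gives $L_{\mathrm{mot}}F^h\simeq i_*i^*L_{\mathrm{mot}}F$. The homology presheaves of $K$ satisfy the hypotheses of Lemma~\ref{lem:descent}. Since the Nisnevich cohomological dimension is finite, the hypercohomology spectral sequence shows that $L_{\Nis}K$ is $\A^1$-invariant. Hence it is $L_{\mathrm{mot}}F^h$, which proves the first assertion.

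The same argument shows that $L_{\Nis}\Omega K$ is $\A^1$-invariant. Both sides of the second map vanish off the closed fibre, so they come from $\SH^{S^1}(k)$. There, equivalences are detected at generic points of smooth schemes. This is Gersten injectivity, which holds over every field \cite{CTHK,HK}. Let $h$ be a homology presheaf of $K$, and let $E$ be the function field of a connected $U_s$. By the spectral sequence it remains to prove that
\[
 h_0(\G_{m,E})\xrightarrow{\ \simeq\ }R\Gamma_{\Nis}(\G_{m,E},a_{\Nis}h_0).
\]
The scheme $\G_{m,E}$ has dimension one. Its $H^1$ is a quotient of $H^1(\A^1_E,a_{\Nis}h_0)$, which is zero by Theorem~\ref{thm:druzhinin}.

For $H^0$, let $J$ be the kernel or the cokernel of $h\to a_{\Nis}h$. It is an $\A^1$-invariant presheaf with transfers, depends only on closed fibres, and vanishes at their generic points. Let $\alpha\in J(U\times\G_m)$. After shrinking $U$ around the generic point of $U_s$, the class $\alpha$ vanishes on the complement of $V(g)$, for some monic $g\in\cO(U)[z]$ with $g(0)$ invertible. Over $U\times\G_m$, with coordinate $t$, put
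\[
 P=z^2g+1-(1+t)\,g/g(0),\qquad Q=zg+1.
\]
The polynomials $P$ and $(z-t)Q$ are monic of the same degree with constant term $-t$. Linear interpolation between them shows that the identity of $U\times\G_m$ is $\A^1$-homotopic to the correspondence $\dv P-\dv Q$. Both $P$ and $Q$ are congruent to $1$ modulo $g$, so this correspondence avoids $V(g)$. Hence $\alpha=0$.
\end{proof}

\subsection{Cancellation}
\begin{proposition}\label{prop:cancellation}
For every $n\geq0$ and $U\in\Aff_S$, the map
\[
 \sigma:C_*L_n^h(U)\longrightarrow C_*L_{n+1}^h(U\otimes\G)
\]
is a quasi-isomorphism.
\end{proposition}
\begin{proof}
We follow \cite[\S4]{VoevCancel}. The additional point is that the cycles are defined only near the closed fibre.

Let $Y$ be a split torus, let $B$ be a neighbourhood of $U\times\G_m$, and let $W\in L(Y\times\G_m)(B)$. Write $t$ for the $\G_m$-coordinate on the source and $u$ for the last coordinate on the target. Call $N$ \emph{large for $W$} if $|W|_s\cap V(t^{N+1}-u)$ is finite over $U_s$. All sufficiently big $N$ are large. Indeed, $B_s=U_s\times\G_m$, so $u$ and $u^{-1}$ satisfy monic equations over $\cO(U_s)[t^{\pm1}]$ on $|W|_s$. Substituting $u=t^{N+1}$ gives monic equations for $t$ and $t^{-1}$ over $\cO(U_s)$.

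Let $N$ be large, and let $f$ be $t^{N+1}-1$ or $t^{N+1}-u$. Regard $W$ as a relative cycle of dimension one over $U$. The locus where $|W|\cap V(f)$ is not quasi-finite over $U$ is closed and misses the closed fibre. Remove it. By (Z3), $W\cdot\dv f$ is then a relative cycle of dimension zero. Take its finite part by Lemma~\ref{lem:finite-part}, push it to $Y$, and call the result $\langle W,f\rangle$. Put
\[
 \rho_N(W)=\langle W,t^{N+1}-1\rangle-\langle W,t^{N+1}-u\rangle\in L(Y)^h(U).
\]
This is independent of $B$ and additive on the subgroup for which $N$ is large. It commutes with pullback in $U$, pushforward in $Y$, and product with an identity map. In particular it commutes with face maps and with the projectors defining the remaining factors $\G$.

On the diagonal $u=t$ of $\G_m$, the two divisors have degrees $N+1$ and $N$. On $u=1$ they coincide. Thus $\rho_N\sigma=\operatorname{id}$ for $N\geq1$. If $\sigma z=\partial w$, choose $N$ large for $w$; then $z=\partial\rho_Nw$. So $\sigma$ is injective on homology.

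For surjectivity, put $M^a=C_*L_{n+a}^h(U\otimes\G^{\otimes a})$. Let $\sigma',\sigma'':M^1\to M^2$ insert an identity factor in the last and in the second last position, respectively. They differ by the simultaneous transposition of the last two factors of source and target.

The transposition of $\G\otimes\G$ is $\A^1$-homotopic to $-1$. To see this, send $(x,y,\lambda)$ to the scheme of ordered pairs of roots of
\[
 z^2-\bigl(\lambda(x+y)+(1-\lambda)(1+xy)\bigr)z+xy.
\]
This is a homotopy from $(x,y)+(y,x)$ to $(xy,1)+(1,xy)$, and the latter is zero in $\G\otimes\G$. Since $L_{n+2}^h$ has transfers, the simultaneous transposition acts on the homology of $M^2$ by $(-1)^2=1$.

For a cycle $z\in M^1$ we can therefore write $\sigma'z-\sigma''z=\partial w$. Apply $\rho_N$ in the last coordinates, with $N$ large for all the chains involved. We have $\rho_N\sigma'z=z$ and $\rho_N\sigma''z=\sigma\rho_Nz$. Hence $z-\sigma\rho_Nz=\partial\rho_Nw$.
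\end{proof}

\begin{corollary}\label{cor:levels}
For every $n\geq0$, the object $i_*\Omega^\infty_\G(\G^{\wedge n}\wedge N_s)$ is the Nisnevich localization of the fibre of $\spe_n$.
\end{corollary}
\begin{proof}
By Propositions~\ref{prop:model} and~\ref{prop:cancellation}, the objects $L_{\Nis}C_*L_n^h$ form a motivically local $\Omega$-prespectrum. It vanishes off the closed fibre. The fibre of the map to it from $(L_n)$ is levelwise in the image of $j_\sharp$. By localization it represents $i_*i^*H\Z_S$, and its terms are the levels of that spectrum. The same statement over $\Spec k$, where $F^h=F$, gives the levels $L_{\Nis}C_*L_n$ of $H\Z_k$. The exchange map is induced by restriction of cycles, so on levels it is \eqref{eq:sp}. Take fibres.
\end{proof}

\section{Weight one and conical points}\label{sec:contractions}
We keep the notation of Section~\ref{sec:henselian}.

\subsection{Cycles on the line}
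Over a singular base, an effective relative cycle on $\A^1$ need not be flat. It is still given by a polynomial, with slightly more general coefficients. Call a family $(f_v)\in\prod_{v\in V}k(v)$ \emph{continuous} if, for every trait $\Spec R\to V$ through a point $v$, with generic point over $\eta$, the image of $f_\eta$ lies in $R$ and reduces to the image of $f_v$. Continuous families form an $\cO(V)$-algebra.

\begin{lemma}\label{lem:polynomials}
Taking the divisor in each fibre identifies monic polynomials of degree $d$ with continuous coefficients with effective elements of degree $d$ in $c(\A^1_V/V)$. Such a cycle lies in $L(\G_m)(V)$ if and only if its constant term vanishes nowhere. If $V$ is affine, these effective cycles generate $L(\G_m)(V)$.
\end{lemma}
\begin{proof}
An effective integral zero-cycle on the line over a field is the divisor of a unique monic polynomial. Over a trait, the closure of that divisor is finite exactly when the coefficients are integral, and it then specializes to the divisor of the reduced polynomial. So an effective relative cycle has continuous coefficients.

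Conversely, let $(f_v)$ be continuous, and let $\Spec A$ be an affine open in a reduced component of $V$, with generic point $\eta$. Then $f_\eta$ is integral over $A$. Otherwise $f_\eta^{-1}$ would lie in a prime ideal of $A[f_\eta^{-1}]$, and a discrete valuation ring dominating the localization at that prime would contradict continuity. The generic divisor of a polynomial with continuous coefficients thus has finite closure, and continuity is precisely the specialization condition.

Every point in the support of an effective cycle $W$ is reached by a trait in that support. Hence the fibre of $|W|$ over $v$ is $|W_v|$, which gives the assertion about constant terms. Finally, if $V$ is affine and $W\in L(\G_m)(V)$, then $z$ and $z^{-1}$ are integral over $\cO(V)$ on $|W|$. So $|W|\subset V(g)$ for a monic $g\in\cO(V)[z]$ with invertible constant term, and $W+e\dv g$ is effective for large $e$.
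\end{proof}

\begin{proposition}\label{prop:weight-one}
The maps $\spe_0$ and $\spe_1$ are quasi-isomorphisms on every $U\in\Aff_S$.
\end{proposition}
\begin{proof}
Both maps are summands of the map induced on Suslin complexes by
\[
 L(\G_m)^h(U)\longrightarrow L(\G_m)(U_s).
\]
This last map is surjective. Since $U_s$ is normal, the target is generated by divisors of monic polynomials over $\cO(U_s)$ with invertible constant term. Such a polynomial lifts to $U$, and its constant term remains invertible near $U_s$.

Let $J(U)$ be the kernel. By Lemma~\ref{lem:polynomials}, an element of $J(U)$ has the form $W=\dv P-\dv Q$ on some neighbourhood. Here $P$ and $Q$ are monic with continuous coefficients, and they agree at every point of $U_s$. After shrinking, they have the same degree. Put
\[
 H(W)=\dv\bigl(\lambda P+(1-\lambda)Q\bigr)-\dv Q.
\]
The first polynomial is monic with continuous coefficients, and it equals $Q$ along $U_s\times\A^1$. Its support therefore misses $z=0$ over a neighbourhood of $U\times\A^1$, and $H(W)\in J(U\times\A^1)$. In each fibre $H(W)$ is the divisor of $\lambda P/Q+1-\lambda$. So it depends only on $W$, and is natural in $U$.

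Thus $H:J\to J(-\times\A^1)$ is a map of presheaves of sets which is the identity at $\lambda=1$ and zero at $\lambda=0$. It contracts the simplicial set $J(U\times\Delta^\bullet)$. The homotopy groups of this simplicial set are the homology groups of $C_*J(U)$, which therefore vanish.
\end{proof}

\subsection{Scaling a cone}
Call $s$ \emph{conical} if there is a finite subintegral morphism $S'\to S$ such that $S'$ is the henselization at its vertex of $\Spec A$, where $A=\bigoplus_{e\geq0}A_e$ is a finitely generated graded algebra over $A_0=k$.

\begin{proposition}\label{prop:conical}
If $s$ is conical, then $N_s=0$. This holds if $\dim S=0$. It also holds if $S$ is one-dimensional and is the henselization of a scheme of finite type over a perfect field.
\end{proposition}
\begin{proof}
By Corollary~\ref{cor:levels}, it suffices to show that every $\spe_n$ is a quasi-isomorphism on each $U$. Henselization commutes with finite base change, so (Z2) allows us to replace $S$ by $S'$. Since two lifts of $U_s$ have a common neighbourhood, we may take $U=U_s\times_kS'$.

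The grading gives a map $\Spec A\times\A^1\to\Spec A$ that fixes the vertex, is the identity at $\lambda=1$, and is the projection to the vertex at $\lambda=0$. It induces maps on the henselizations of $U_s\times_k\Spec A\times\Delta^m$ along $U_s\times\Delta^m$, compatibly in $m$. These are not $S'$-morphisms, but $L_n$ is functorial for all morphisms of schemes. They show that pullback along $U\to U_s$ is a homotopy inverse of $\spe_n$.

If $\dim S=0$, take $S'=\Spec k$. In the one-dimensional case, let $k_0$ be the perfect ground field. The normalization of $S_{\mathrm{red}}$ is finite. It is a disjoint union of spectra of henselian discrete valuation rings $R_a$, with residue fields $k_a$ finite over $k$. Lift a separating transcendence basis $t_1,\ldots,t_r$ of $k_a/k_0$ to $R_a$, and choose a uniformizer $u_a$. Then $R_a$ is ind-\'etale over $k_0(t_1,\ldots,t_r)[u_a]$. By Hensel's lemma it contains $k_a$ as a coefficient field, and $R_a\simeq k_a[u_a]^h_{(u_a)}$. The ring
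\[
 \Bigl(\prod_aR_a\Bigr)\times_{\prod_ak_a}k
\]
is finite and subintegral over $\cO(S)$. It is the henselization of $k\oplus\bigoplus_au_ak_a[u_a]$, so $s$ is conical.
\end{proof}

\section{The base change theorems}\label{sec:conclusion}
\subsection{The pointwise comparison}
\begin{proof}[Proof of Theorem~\ref{thm:point}]
Assertion (i) is Corollary~\ref{cor:effective}. For (ii), henselize $S$ at $s$. If $N_s=0$, Corollary~\ref{cor:levels} shows that every $\spe_n$ is a local quasi-isomorphism. Conversely, suppose that $\spe_\delta$ is one. Then $\Omega^\infty_\G(\G^{\wedge\delta}\wedge N_s)=0$, that is,
\[
 \operatorname{Hom}\bigl(\G^{\wedge-\delta}\wedge\Sigma^\infty X_+[m],\,N_s\bigr)=0
 \qquad(X\in\Sm_{k(s)},\ m\in\Z).
\]
Every map from a $(-\delta)$-effective spectrum to $N_s$ is therefore zero. By (i), this applies to the identity of $N_s$. Assertion (iii) follows from (ii) and Proposition~\ref{prop:weight-one}.
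\end{proof}

\subsection{Global bases}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that $N_s=0$ at every point of $S$. By Proposition~\ref{prop:points}, we may assume that $S$ itself is of one of the kinds (a)--(c). Theorem~\ref{thm:point} handles all points with $\delta(k(s))\leq1$, and hence all of case (c).

In cases (a) and (b), let $s$ have $\delta(k(s))\geq2$. The field $k(s)$ is finitely generated over a perfect field of positive characteristic, so $\delta(k(s))$ is its transcendence degree, which is $\dim\overline{\{s\}}$. Moreover
\[
 \dim\cO_{S,s}+\dim\overline{\{s\}}\leq\dim S.
\]
Thus $\dim\cO_{S,s}\leq1$ in case (a), and $\dim\cO_{S,s}=0$ in case (b). Proposition~\ref{prop:conical} gives $N_s=0$.

Proposition~\ref{prop:points} now shows that $\mu_S$ is an equivalence. For $f:T\to S$ in the class, the identity $\mu_T\simeq\tau_f\circ f^*\mu_S$ shows that $\tau_f$ is an equivalence.
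\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cohomology}]
By adjunction, the groups in question are represented by $H\Z_X$, and hence by $M\Z_X$. This is the zeroth slice of the sphere, by \cite[Theorem~B.4]{BH} and \cite[Corollary~9.7]{BEM}, and it represents the theory of \cite{BEM}. A spectrum pulled back from $\Spec\Z$ satisfies cdh descent \cite{Cisinski}, which gives the exact sequences. The comparison with Bloch's complexes over Dedekind domains is proved for $M\Z$ in \cite{Spitzweck}.
\end{proof}

Because the argument is pointwise, it reaches some further arithmetic schemes.

\begin{corollary}\label{cor:arithmetic}
Let $\cO$ be the ring of integers of a number field. Then $\mu_S$ is an equivalence if $S$ is strictly semistable over $\cO$, of any dimension, or if $S$ is flat and of finite type over $\cO$, of dimension at most three, with generically reduced fibres.
\end{corollary}
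\begin{proof}
Points of characteristic zero have $\delta=0$. Near a point of a closed fibre, a strictly semistable scheme is smooth over $\Spec\cO_{\mathfrak p}[y_1,\ldots,y_a]/(y_1\cdots y_a-\pi)$, where $\pi$ is a uniformizer and $a$ is the number of branches through the point. The point maps to the origin, whose residue field is finite. In the second case, a point with $\delta\geq2$ is a generic point of a closed fibre, and $S$ is smooth over $\cO$ there. In both cases apply Theorem~\ref{thm:point} and Proposition~\ref{prop:points}.
\end{proof}

\begin{remark}[Scope of the result]\label{rem:scope}
Theorem~\ref{thm:point} reduces the integral conjecture at any point with finite $\delta$ to the single map $\spe_\delta$. Our contraction of its kernel uses the fact that a cycle on the line is determined by a polynomial whose coefficients can be varied freely. Cycles on $\G_m^n$ have no such description for $n\geq2$. We therefore make no assertion about points with $\delta\geq2$, unless they are conical or lie smoothly over a point already treated. Among regular schemes of finite type over $\Z$, the first case left undecided is the generic point of a multiple component of a fibre of an arithmetic threefold.
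\end{remark}

\end{document}
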